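\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\res}[2]{\langle #1\rangle_{#2}}

\title{Universal Metric Spaces of Polynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a single metric space with $n^{O(1)}$ points into which every connected $n$-vertex graph, and every $n$-point metric of polynomial aspect ratio, embeds with distortion $2^{O((\log\log n)^2)}$.
The previous bound for hosts of this size was polynomial in $n$, and polynomial distortion is unavoidable with a constant number of trees or of real coordinates.
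We also prove that polynomial size forces distortion $\Omega(\log n)$.
This follows from a tight bound for embedding random regular graphs into hosts of any size, which answers a question of Altschuler, Dodos, Tikhomirov and Tyros (2025).
The construction rounds all Lipschitz functions on a metric space at once, so that at each point their values share most of their low-order digits.
\end{abstract}

\paragraph{AI disclosure.}
The proofs and the text of this paper were produced by an AI model.

\section{Introduction}

A \emph{universal host} is one metric space that approximately contains every metric of a given size.
Each point can then be replaced by its name in the host, and distances can be read from the names alone.

\begin{definition}
A map $F:(X,d_X)\to(U,d_U)$ has \emph{distortion} $D$ if, for some $c>0$, all $x,y\in X$ satisfy
$c\cdot d_X(x,y)\le d_U(F(x),F(y))\le cD\cdot d_X(x,y)$.
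\end{definition}

\begin{definition}
A metric space $U$ is \emph{$(n,D)$-universal} if every metric space with at most $n$ points and aspect ratio at most $n$ embeds into $U$ with distortion $D$.\footnote{The aspect ratio is the largest distance divided by the smallest nonzero one. A finite host requires some bound on it. The definition includes all connected unweighted graphs on $n$ vertices. For aspect ratio $\Phi>n$, replace $n$ by $\Phi$.}
\end{definition}

A host of size $n^{O(k)}$ describes a point by $O(k)$ words of $\log n$ bits.
How accurate can such a description be when $k$ is constant?
One approach is a \emph{tree cover}, where a point is described by its positions in $k$ trees.
Bartal, Fandina and Neiman~\cite{BFN22} asked whether $O(1)$ trees can give distortion $O(\log n)$.
They cannot: Chen, Huang, Tan and Xu~\cite{CHTX26} proved a lower bound of $\Omega_k(n^{1/(k-1)^2})$ for $k\ge3$, which Petruschka, Petruschka and Tzalik~\cite{PPT26} nearly matched with $n^{O(1/k^2)}\log n$.
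Another approach is to use $k$ real coordinates.
Here Matou\v{s}ek~\cite{Mat90} proved that distortion $n^{\Omega(1/k)}$ is necessary for fixed $k$.
Rounding his embedding into $\R^k$ to a grid gives what is, to our knowledge, the best previous bound on small hosts:

\begin{theorem}[\cite{Mat90}]\label{thm:mat}
For $3\le k\le\log n$, there is an $(n,O(n^{2/k}\log^{3/2}n))$-universal space with $n^{O(k)}$ points.
\end{theorem}

Thus polynomial size came with polynomial distortion, and polylogarithmic distortion came with size $2^{\log^{2-o(1)}n}$, as it does in Bourgain's embedding~\cite{Bou85}.
Altschuler, Dodos, Tikhomirov and Tyros~\cite{ADTT25} asked for the least size of a host for all $n$-vertex graphs.
They showed that it is $\exp(n^{\Theta(1/D)})$ when $D\le\log n/\log\log n$.

Our main result is that the polynomial barrier, which holds for both trees and coordinates, does not hold for small hosts.

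\begin{theorem}[Main Result]\label{thm:main}
For all integers $n$ and $2\le K\le\log n$, there is an explicit set $U\subset\Z^{O(\log^3n)}$ of $n^{O(K)}$ points which, with the $\ell_\infty$ metric, is $(n,D)$-universal for
\[
D=(\log n)^{O(\log\log n/\log K)}.
\]
\end{theorem}

We prove it in Section~\ref{sec:main}.
Taking $K=2$ and $K\approx\log^\varepsilon n$ gives:

\begin{corollary}\label{cor:main}
There is an $(n,2^{O((\log\log n)^2)})$-universal space with $n^{O(1)}$ points.
For every fixed $0<\varepsilon<1$, there is an $(n,(\log n)^{O(1/\varepsilon)})$-universal space with $2^{O(\log^{1+\varepsilon}n)}$ points.
\end{corollary}

The first host can be made an unweighted graph of polynomial size, by joining every two points of $U$ by a path whose length is their distance.
Any structure built once on the host also serves all input metrics.
For example, applying~\cite{PPT26} to $U$ gives $O(\sqrt{\log n})$ trees, depending only on $n$, that cover each of these metrics with distortion $2^{O((\log\log n)^2)}$ after scaling.
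A single $O(\log n)$-bit name determines the positions of a point in all the trees.

As a warm-up, Section~\ref{sec:warmup} treats random regular graphs.
For a host with $N$ points, a lower bound of $\Omega(\log n/\log\log N)$ was proved in~\cite{ADTT25} and shown to be tight for $N\ge n^{\log^cn}$, $c>2$.
The remaining range, including $N=n^{O(1)}$, was posed there as an open question.
We settle it for all $N\ge n$.

\begin{theorem}\label{thm:random}
Fix $d\ge3$, let $N\ge n$, and set $D^*=1+\log n/\log(2+\log_nN)$.
Let $G$ be a uniformly random $d$-regular graph on $n$ vertices.
For each host with at most $N$ points, with probability $1-o(1)$ every embedding of $G$ has distortion $\Omega_d(D^*)$.
For some such host, with probability $1-o(1)$ there is an embedding with distortion $O_d(D^*)$.
\end{theorem}

So the optimal distortion of a universal host of polynomial size lies between $\Omega(\log n)$ and $(\log n)^{O(\log\log n)}$.
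We do not close this gap.

Throughout, $B(x,r)$ is the closed ball of radius $r$ around $x$, $\|\cdot\|$ is the $\ell_\infty$ norm, and $y_+=\max\{y,0\}$.
Logarithms are in base $2$ unless indicated otherwise.
We may assume that $n$ is sufficiently large.

\section{Warm-up: Tight Bounds for Random Regular Graphs}\label{sec:warmup}

We prove Theorem~\ref{thm:random}, allowing constants to depend on $d$.
We use two standard facts~\cite{Bol80,Bol88}.
There are $n^{dn/2}e^{-O(n)}$ labeled $d$-regular graphs when $dn$ is even.
Also, for some constant $h>0$, all but an $o(1)$ fraction of them satisfy $|B(v,t)|\ge\min\{n/2,(1+h)^t\}$ for all $v,t$ and have diameter $O(\log n)$.
We consider only these graphs.
Let $T=2+\log_nN$.

\paragraph{Upper bound.}
Take the largest integer $1\le t\le\log n$ with $2d^t\le\log_nN$.
If there is none, then $T=O(1)$ and the uniform metric on $n$ points suffices.
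Otherwise, let the host consist of the vectors in $[0..t]^n$ with at most $d^t$ nonzero coordinates.
There are at most $(nt+1)^{d^t}\le N$ of them.
The map $v\mapsto((t-d_G(v,u))_+)_u$ lands in this host and realizes the distances $\min\{d_G,t\}$.
Its distortion is $O(1+\log n/t)=O(D^*)$.

\paragraph{Lower bound.}
The bound is trivial if $T>n^{1/10}$, so assume otherwise.
Let $t=O(\log T)$ be the least integer with $(1+h)^t\ge10T$, and let $D=\log n/(16t\log d)$.
We may assume $D\ge1$.
Fix a host $U$, and suppose that $F:G\to U$ has distortion $D$ with scaling factor $c$.
We give a short description of $G$.
As in~\cite{ADTT25}, we record $F$ only on a small set of seeds.

Let $S$ be a maximal set of vertices with pairwise distances greater than $2t$.
The balls of radius $t$ around them are disjoint, so $|S|\le n/(10T)$.
Take a shortest-path forest rooted at $S$, and let $\pi(v)$ be the root of $v$, so $d_G(v,\pi(v))\le2t$.
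Let $\theta$ be the largest distance in $U$ that is at most $5tcD$, and define
\[
Q(u)=\{v: d_U(F(\pi(u)),F(\pi(v)))\le\theta\}.
\]
Every neighbor $v$ of $u$ lies in $Q(u)$, since $d_G(\pi(u),\pi(v))\le5t$.
Conversely, $Q(u)\subseteq B(\pi(u),7tD)$, so $|Q(u)|\le d^{8tD}=\sqrt n$.

Record the forest ($n^n$ options), the values of $F$ on $S$ ($N^{|S|}\le n^{n/10}$ options), and $\theta$ ($N^2=e^{o(n)}$ options).
These determine all the sets $Q(u)$.
Then go through the vertices $u$ in order, and name each missing neighbor of $u$ by its position in $Q(u)$.
There are $dn/2-n+|S|$ edges outside the forest, and $|S|\le n/30$.
As $d\ge3$, the number of descriptions is at most
\[
n^{\,n+n/10+(dn/2-n+n/30)/2}\cdot e^{o(n)}\le n^{dn/2-n/10}.
\]
This is an $o(1)$ fraction of all $d$-regular graphs, which proves Theorem~\ref{thm:random}.\qed

\medskip
The upper bound relied on the small diameter of $G$.
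A general graph has about $\log n$ distance scales.
A coordinate that detects large distances cannot be rounded coarsely, since it would then jump across some edge.
It needs about $\log n$ bits of precision, which is our entire budget, and by~\cite{Mat90} a constant number of coordinates cannot suffice.
We will therefore use many precise coordinates and make them \emph{share their low-order digits}.

\section{Proof of Main Theorem~\ref{thm:main}}\label{sec:main}

Fix a metric space $(X,d)$ with at most $n$ points, scaled so that its nonzero distances lie in $[\rho^5,n\rho^5]$, where $\rho$ is defined below.
We may assume $K\ge8$.
Set
\[
\ell=\lceil\log n\rceil,\quad \rho=\ell^8,\quad J=\lfloor\log_\rho n\rfloor,\quad
P=1+\lceil\log_K\ell\rceil,\quad \Lambda=\ell\rho^{3P}+1 .
\]
Note that $J+1\le\ell$ and $\ell\le K^{P-1}\le\ell^2$.

A \emph{digit chain} of length $L$ is a sequence of integers $y_0=0,y_1,\dots,y_L$ in which every $y_t$ with $t\ge1$ has the form
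\[
y_t=b\rho^i\pm y_{t'}\qquad\text{for some } t'<t,\quad b\in[0..\rho^2],\quad i\in[0..J].
\]
Our host $U$ consists of all vectors in $\Z^m$ that have at most $L$ nonzero coordinates, all of which occur in one digit chain of length $L$.
The values $m=O(\ell^3)$ and $L=O(K\log_\rho n)$ depend only on $n$ and $K$, and are fixed in Section~\ref{sec:reduction}.
Choosing first the chain and then the nonzero coordinates, we get
\[
|U|\le\big(2L(\rho^2+1)(J+1)\big)^L\cdot\big(m(L+1)\big)^L=\rho^{O(L)}=n^{O(K)} .
\]

For an integer $y$, let $\res{y}{i}$ be the distance from $y$ to the nearest multiple of $\rho^i$.
It records the last $i$ digits of $y$ in base $\rho$, up to sign.
The heart of the proof is the following rounding statement.

\begin{claim}\label{claim:rounding}
To every $j\in[0..J]$ and every $1$-Lipschitz $f:X\to\R$, one can assign a $\Lambda$-Lipschitz function $R_jf:X\to\Z$ with $|R_jf-f|\le\ell^2\rho^j$, so that every $x\in X$ has the following property:
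\begin{itemize}
\item[\textbf{(P)}] There are sets $S_1(x),\dots,S_J(x)$ of total size $O(K\log_\rho n)$ such that $\res{R_jf(x)}{i}\in S_i(x)$ for all $1\le i\le j\le J$ and all $1$-Lipschitz $f$.
\end{itemize}
\end{claim}

The idea is to build a few functions, called a \emph{chart}, that separate nearby points at a given scale.
We approximate $f$ by minima and maxima of these functions, with signs, and with shifts that are multiples of $\rho^j$.
A minimum or maximum equals one of its arguments, so the approximation inherits its last $j$ digits from the chart.
A chart needs many functions only at scales where balls grow quickly, and the total growth around a point is at most $n$.
When the growth slows down at a finer scale, the large chart is itself approximated using a smaller and steeper one.
There are $P$ chart sizes, and each costs a factor of $\rho^3$ in the Lipschitz constant.

Section~\ref{sec:charts} builds the charts, Section~\ref{sec:rounding} proves Claim~\ref{claim:rounding}, and Section~\ref{sec:reduction} deduces Theorem~\ref{thm:main}.

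\subsection{Local dimension and charts}\label{sec:charts}

This subsection adapts known tools.
These are charging to local volume growth~\cite{KLMN05}, exponential shifts~\cite{MPX13}, and the use of the local lemma to separate points with few coordinates that are reused across scales~\cite{GKL03,ABN08}.

For $x\in X$ and $s\in\Z$, define the \emph{local dimension}
\[
\dim_s(x)=\sum_{t\ge1}2^{-t}\log_\rho\frac{|B(x,\rho^{s+t})|}{|B(x,\rho^s)|}.
\]
It has the following properties, where $c\ge0$ is an integer.
\begin{itemize}
\item[(D1)] $\dim_s(x)\le\log_\rho n\le K^{P-1}$, and $\sum_{s\in\Z}\dim_s(x)\le2\log_\rho n$.
\item[(D2)] $\dim_{s+c}(x)\le2^c\dim_s(x)$.
\item[(D3)] If $d(x,z)\le\rho^{s+c}$, then $\dim_{s+c+1}(x)\le2^{c+2}\dim_s(z)$.
\end{itemize}
For (D1), the $t$-th logarithm telescopes over $s$ to $t\log_\rho|X|$, and $\sum_tt2^{-t}=2$.
For (D2), shrink the ball in the denominator to radius $\rho^s$ and shift the index $t$.
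For (D3), do the same using $B(z,\rho^s)\subseteq B(x,\rho^{s+c+1})$ and $B(x,\rho^{s+c+1+t})\subseteq B(z,\rho^{s+c+2+t})$.

\begin{claim}\label{claim:separate}
Let $s\in\Z$, let $q\ge1$ be an integer, and let $W\subseteq X$ satisfy $\dim_s(x)\le q$ for all $x\in W$.
For every $\ell$-Lipschitz $h:X\to\R^{400q}$ there is a $1$-Lipschitz $u:X\to[0,\rho^{s+1}]^{400q}$ such that
\[
\|(h+u)(x)-(h+u)(z)\|\ge\rho^{s+1/2}
\quad\text{for all $x,z\in W$ with } 3\rho^{s+1}\le d(x,z)\le\rho^{s+4}.
\]
\end{claim}

\begin{proof}
By rescaling, assume $s=0$.
Let $V$ be a maximal subset of $W$ with pairwise distances greater than $2$, and let $M=\rho^{32q}$.
Every $v\in V$ satisfies $|B(v,\rho^5)|\le M|B(v,1)|$.
Hence a ball of radius $2\rho^4$ contains at most $M$ points of $V$.
Indeed, their unit balls are disjoint and lie in $B(v,\rho^5)$, where $v$ is the one whose unit ball is smallest.

For $v\in V$ and $i\le400q$, draw independent exponential variables $\xi_{v,i}$ of mean $\rho/(2\ell)$, and let
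\[
u_i(x)=\max_{v\in V}\big(\min\{\xi_{v,i},\rho\}-d(x,v)\big)_+
\]
(or $0$ if $V$ is empty).
This function is $1$-Lipschitz, takes values in $[0,\rho]$, and depends only on the variables $\xi_{v,i}$ with $d(x,v)\le\rho$.

Fix $x\in V$ and $i$.
Except with probability $ne^{-2\ell}\le1/n$, the value $u_i(x)$ equals $\max_v(\xi_{v,i}-d(x,v))$.
This maximum falls in a given interval $[y,y+\delta]$ with probability at most $2\ell\delta/\rho$.
To see this, condition on which terms are at least $y$.
If there is one, then by memorylessness the first such term exceeds $y+\delta$ with probability at least $e^{-2\ell\delta/\rho}$.

Call a pair $v,v'\in V$ with $2\rho<d(v,v')\le2\rho^4$ \emph{bad} if $\|(h+u)(v)-(h+u)(v')\|<2\sqrt\rho$.
The coordinates of $u(v)$ and $u(v')$ are all independent, so the pair is bad with probability at most
\[
(8\ell/\sqrt\rho+1/n)^{400q}\le\rho^{-100q}\le M^{-3}.
\]
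Two such events share a variable only if they have endpoints within distance $2\rho$.
So each shares variables with at most $2M^2$ others.
Since $e(2M^2+1)M^{-3}\le1$, the Lov\'asz local lemma gives an outcome with no bad pair.

Given $x,z$ as in the claim, move each to a point of $V$ within distance $2$.
The resulting pair is among those considered above, and $h+u$ is $(\ell+1)$-Lipschitz.
So $x$ and $z$ are separated by at least $2\sqrt\rho-4(\ell+1)\ge\sqrt\rho$.
\end{proof}

Charts are indexed by a \emph{level} $j$, which sets the precision $\rho^j$, and a \emph{tier} $p$, which sets the number of functions.
For $j\in[0..J]$ and $p\in[0..P]$, define the slopes
\[
\sigma_p=\rho^{3(P-p)},\qquad \lambda_{j,p}=(J+1-j)\sigma_p\le\ell\sigma_p .
\]
For all $j\in\Z$ and $p\in[0..P-1]$, let $s(j,p)=j-3(P-p)$, so that $\sigma_p\rho^{s(j,p)}=\rho^j$.
Define a \emph{domain} $W_{j,p}$ and a smaller \emph{core} $C_{j,p}$ by
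\[
W_{j,p}=\{x:\dim_{s(j,p)}(x)\le64K^p\},\qquad C_{j,p}=\{x:\dim_{s(j,p)}(x)\le K^p\}.
\]
By (D1), (D2) and $K\ge8$,
\begin{equation}\label{eq:nested}
C_{j,0}\subseteq C_{j,1}\subseteq\dots\subseteq C_{j,P-1}=X.
\end{equation}
By (D3) with $c=4$, a point near a core lies in the domain five levels up:
\begin{equation}\label{eq:near}
z\in C_{j,p}\ \text{ and }\ \sigma_{p+1}d(x,z)\le\rho^{j+1}\quad\Longrightarrow\quad x\in W_{j+5,p}.
\end{equation}

For $p<P$, let $m_p=400\cdot64K^p$.
We define the charts $a_{j,p}:X\to\R^{m_p}$ for $j=J,\dots,0$, starting from $a_{J+1,p}=0$.
Apply Claim~\ref{claim:separate} with $s=s(j,p)$, $q=64K^p$, $W=W_{j,p}$ and $h=a_{j+1,p}/\sigma_p$, and set $a_{j,p}=\sigma_p(h+u)$.
By induction, $a_{j,p}$ is $\lambda_{j,p}$-Lipschitz, so the claim applies at every step.
It gives
\begin{equation}\label{eq:close}
\|a_{j-1,p}(x)-a_{j,p}(x)\|\le\rho^j\qquad\text{for all $x\in X$ and $j\ge1$,}
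\end{equation}
and, for all $x,z\in W_{j,p}$,
\begin{equation}\label{eq:sep}
3\rho^{j-2}\le\sigma_{p+1}d(x,z)\le\rho^{j+1}\quad\Longrightarrow\quad\|a_{j,p}(x)-a_{j,p}(z)\|\ge\rho^{j+1/2}.
\end{equation}

\subsection{The rounding problem}\label{sec:rounding}

We now prove Claim~\ref{claim:rounding}.
We round a larger family of objects, called \emph{nodes}.
Each node has a level $j\in[0..J]$, a tier $p\in[0..P]$, and a $\lambda_{j,p}$-Lipschitz function $X\to\R$.
There are two kinds:
\begin{itemize}
\item An \emph{anchor} $(j,p,i)$, for $p<P$ and $i\in[1..m_p]$, whose function is the $i$-th coordinate of $a_{j,p}$.
\item A \emph{guest} $(j,p,f)$, whose function is an arbitrary $\lambda_{j,p}$-Lipschitz $f$.
\end{itemize}
For a node $\nu$ of level $j\ge1$, its \emph{successor} $\nu^-$ is the anchor $(j-1,p,i)$ or the guest $(j-1,p,f)$, respectively.
By~\eqref{eq:close}, the functions of $\nu$ and $\nu^-$ differ by at most $\rho^j$.

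Let $E_p=2\cdot14^p$.
Since $K\ge8$ and $n$ is large, $E_P\le\ell^2$.
For each node $\nu$ of level $j$ and tier $p$, with function $f$, we define a $\Lambda$-Lipschitz function $\hat\nu:X\to\Z$ satisfying
\begin{equation}\label{eq:error}
|\hat\nu-f|\le E_p\rho^j.
\end{equation}
We then take $R_jf=\hat\nu$ for the guest $\nu=(j,P,f)$.

\paragraph{The construction.}
We use induction on $j$, and within a level, induction on $p$.
If $j=0$, let $\hat\nu=\lfloor f\rfloor$.
This is $\Lambda$-Lipschitz because nonzero distances are at least $1$.

Let $j\ge1$.
All errors at level $j-1$ are at most $E_P\rho^{j-1}\le\rho^j$, so $|\widehat{\nu^-}-f|\le2\rho^j$.
If $p=0$, let $\hat\nu=\widehat{\nu^-}$, which satisfies~\eqref{eq:error}.
For $p\ge1$, we use the following notation.
\begin{itemize}
\item $Z=C_{j,p-1}$ if $\nu$ is an anchor, and $Z=W_{j,p-1}$ if $\nu$ is a guest.
\item $a=a_{j,p-1}$, and $\hat a$ is the vector of the rounded anchors $(j,p-1,i)$.
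\item $\lambda=\lambda_{j-1,p}=\lambda_{j,p}+\sigma_p$, and $\gamma_z$ is the guest $(j-1,p,\lambda\, d(\cdot,z))$.
\item $\eta=2E_{p-1}\rho^j$, and $[y]$ is $y$ rounded down to a multiple of $\rho^j$, coordinatewise for vectors.
\end{itemize}
For $z\in Z$, let
\[
\alpha_z(x)=[f(z)]-3\eta+\|\hat a(x)-[a(z)]\|,\qquad
\beta_z(x)=[f(z)]-6\eta+\hat\gamma_z(x),
\]
and define
\begin{equation}\label{eq:def}
\hat\nu(x)=\min\Big\{\widehat{\nu^-}(x),\ \min_{z\in Z}\max\{\alpha_z(x),\beta_z(x)\}\Big\}.
\end{equation}
The terms $\alpha_z$ come from McShane's extension formula~\cite{McS34}, with distances measured in the chart.
The terms $\beta_z$ rule out distant points $z$, which the chart may fail to separate from $x$.

The function $\hat\nu$ is integer-valued.
It is $\Lambda$-Lipschitz because shifts, sign changes, minima and maxima preserve this property.
In particular, the Lipschitz constant does not grow from one level to the next.
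By induction, each of the following holds up to an additive error of at most $\eta$:
\begin{equation}\label{eq:approx}
\begin{aligned}
\widehat{\nu^-}(x)&\approx f(x),\\
\alpha_z(x)&\approx f(z)-3\eta+\|a(x)-a(z)\|,\\
\beta_z(x)&\approx f(z)-6\eta+\lambda\,d(x,z).
\end{aligned}
\end{equation}
As $f$ is $(\lambda-\sigma_p)$-Lipschitz, we get $\beta_z(x)\ge f(x)+\sigma_pd(x,z)-7\eta$.
Thus $f-7\eta\le\hat\nu\le f+\eta$, which proves~\eqref{eq:error} since $7\eta=E_p\rho^j$.
Moreover, if $z$ attains the outer minimum in~\eqref{eq:def}, then
\begin{equation}\label{eq:local}
\sigma_pd(x,z)\le8\eta\le16\ell^2\rho^j\le\rho^{j+1}.
\end{equation}

The next claim says that on $Z$, the value always comes from the smaller chart.

\begin{claim}\label{claim:down}
If $x\in Z$, then $\hat\nu(x)=\alpha_z(x)$ for some $z\in Z$.
\end{claim}

\begin{proof}
By~\eqref{eq:approx}, $\max\{\alpha_x(x),\beta_x(x)\}\le f(x)-2\eta<\widehat{\nu^-}(x)$.
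So the minimum in~\eqref{eq:def} is attained by some $z\in Z$.
It suffices to show that $\alpha_z(x)\ge\beta_z(x)$.
By~\eqref{eq:approx} again,
\[
\alpha_z(x)-\beta_z(x)\ge\|a(x)-a(z)\|-\lambda\,d(x,z)+\eta.
\]
If $\sigma_pd(x,z)<3\rho^{j-2}$, then $\lambda\,d(x,z)\le3\ell\rho^{j-2}\le\eta$, and we are done.
Otherwise, \eqref{eq:local} allows us to apply~\eqref{eq:sep} to $x,z\in W_{j,p-1}$, which gives
\[
\|a(x)-a(z)\|\ge\rho^{j+1/2}\ge16\ell^3\rho^j\ge\lambda\,d(x,z).\qedhere
\]
\end{proof}

\paragraph{Proof of Property (P).}
Fix $x\in X$.
All additive constants in~\eqref{eq:def} are multiples of $\rho^j$.
So for every node $\nu$ of level $j\ge1$ and tier $p$, there is a node $\mu$ with
\[
\hat\nu(x)\equiv\pm\hat\mu(x)\pmod{\rho^j},
\]
given by the term that determines $\hat\nu(x)$.
We fix one such $\mu$ for each $\nu$, and call $\nu\to\mu$ a \emph{step}.
There are three types of steps:
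\begin{description}
\item[Stay:] $\mu=\nu^-$.
\item[Side:] $\mu=\gamma_z$, for some $z\in Z$ satisfying~\eqref{eq:local}.
\item[Down:] $\mu$ is an anchor of level $j$ and tier $p-1$.
\end{description}
Stay and side steps keep the tier and lower the level by one.
By Claim~\ref{claim:down}, we can and do choose a down step whenever $p\ge1$ and $x\in Z$.

A \emph{trail} starts at a guest of tier $P$ and follows steps until it reaches level $0$.
For $i\in[1..J]$, let $A_i$ be the set of nodes at which some trail arrives by a step from level $i$ to level $i-1$.
Set
\[
S_i(x)=\{\res{\hat\mu(x)}{i}:\mu\in A_i\}.
\]
Steps from levels at least $i$ preserve $\res{\cdot}{i}$.
Therefore $\res{R_jf(x)}{i}\in S_i(x)$ whenever $j\ge i$, and it remains to bound $\sum_i|A_i|$.

Let $t_i\le P-1$ be the least $p$ with $x\in C_{i,p}$.
By~\eqref{eq:nested}, every node of level $i$ and tier above $t_i$ steps down.
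So all nodes in $A_i$ have tier at most $t_i$.
For each $p\le t_i$, at most $m_p$ of them are anchors of tier $p$.

We claim that at most $6m_p$ of them are guests of tier $p$.
This is where we use the gap between cores and domains.
Consider a trail that reaches such a guest.
Since $p<P$, the trail entered tier $p$ at an anchor.
It later took a side step from an anchor of some level $h\ge i$, so in particular $p\ge1$.
After that, it passed through guests of levels $h-1,\dots,i$ without stepping down.
Hence
\begin{align*}
x&\in W_{h+5,p-1} &&\text{by~\eqref{eq:near} and~\eqref{eq:local}, as the anchor uses $Z=C_{h,p-1}$,}\\
x&\notin W_{j,p-1}\ \text{ for } i\le j<h &&\text{as a guest of level $j$ uses $Z=W_{j,p-1}$.}
\end{align*}
Let $j^*$ be the least integer $j\ge i$ with $x\in W_{j,p-1}$.
It does not depend on the trail, and we have shown that $h\le j^*\le h+5$.
So there are at most $6$ choices for $h$, and at most $6m_p$ choices for the anchor.
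The anchor determines the rest of the trail, which proves the bound.

It follows that $|A_i|\le7\sum_{p\le t_i}m_p=O(K^{t_i})$.
If $t_i=p+1\ge1$, then $\dim_{s(i,p)}(x)>K^p$, and the pair $(s(i,p),p)$ determines $i$.
Thus, by (D1),
\[
\sum_{i=1}^JK^{t_i}\ \le\ J+\sum_{s\in\Z}\ \sum_{p\ge0:\,K^p<\dim_s(x)}K^{p+1}
\ \le\ J+2K\sum_{s\in\Z}\dim_s(x)\ =\ O(K\log_\rho n).
\]
This establishes Property (P) and completes the proof of Claim~\ref{claim:rounding}.\qed

\subsection{Reduction to the rounding problem}\label{sec:reduction}

It remains to find a sparse embedding whose coordinates we can round.

\begin{claim}\label{claim:sparse}
There are families $\mathcal F_0,\dots,\mathcal F_J$ of $1$-Lipschitz functions on $X$, with $O(\ell^3)$ functions in total, such that:
\begin{enumerate}
\item[(i)] The functions in $\mathcal F_j$ take values in $[0,\rho^{j+2}]$.
\item[(ii)] If $\rho^{j+5}\le d(x,y)<\rho^{j+6}$, then $|f(x)-f(y)|\ge\rho^{j+1}$ for some $f\in\mathcal F_j$.
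\item[(iii)] At each point, only $O(K\log_\rho n)$ of the functions are nonzero.
\end{enumerate}
\end{claim}

\begin{proof}
Fix $j$.
For $p\in[0..P-1]$, let $Y_p$ consist of the points $x$ for which $p$ is the least tier with $\dim_{j+3}(x)\le K^p$.
By (D1), these sets partition $X$.
For each nonempty $Y_p$, obtain $u$ from Claim~\ref{claim:separate} with $s=j+3$, $q=K^p$, $W=Y_p$ and $h=0$.
Add to $\mathcal F_j$ the $400K^p+1$ functions
\[
\chi=(\rho^{j+2}-d(\cdot,Y_p))_+\qquad\text{and}\qquad f_i=\min\{u_i/\rho^2,\chi\}.
\]
They are $1$-Lipschitz and satisfy (i), and $f_i=u_i/\rho^2$ on $Y_p$.
The total number of functions is $O((J+1)K^{P-1})=O(\ell^3)$.

For (ii), let $x\in Y_p$.
If $d(y,Y_p)\ge\rho^{j+1}$, then $\chi$ works.
Otherwise, take $y'\in Y_p$ with $d(y,y')<\rho^{j+1}$.
Then $3\rho^{j+4}\le d(x,y')\le\rho^{j+7}$, so some $i$ has $|f_i(x)-f_i(y')|\ge\rho^{j+3/2}$.
Hence $|f_i(x)-f_i(y)|\ge\rho^{j+3/2}-\rho^{j+1}\ge\rho^{j+1}$.

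For (iii), suppose that a function built for $j$ and $p$ is nonzero at $x$.
Then some $z\in Y_p$ has $d(x,z)\le\rho^{j+2}$, and (D3) with $c=0$ gives $\dim_{j+3}(z)\le4\dim_{j+2}(x)$.
So either $p=0$ or $K^{p-1}<4\dim_{j+2}(x)$.
Thus $O(1+K\dim_{j+2}(x))$ functions of $\mathcal F_j$ are nonzero at $x$.
Summing over $j$ and using (D1) proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=O(\ell^3)$ be the bound on the number of functions in Claim~\ref{claim:sparse}.
Define $F:X\to\Z^m$ by giving each $j$ and each $f\in\mathcal F_j$ the coordinate
\[
F_{j,f}(x)=\big(R_jf(x)-\ell^2\rho^j\big)_+ ,
\]
and setting any remaining coordinates to zero.
By Claim~\ref{claim:rounding}, $F$ is $\Lambda$-Lipschitz and
\[
f-2\ell^2\rho^j\le F_{j,f}\le f .
\]
Every pair $x\ne y$ satisfies $\rho^{j+5}\le d(x,y)<\rho^{j+6}$ for some $j\in[0..J]$.
By (ii),
\[
\|F(x)-F(y)\|\ge\rho^{j+1}-2\ell^2\rho^j\ge\frac{d(x,y)}{2\rho^5}.
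\]
So the distortion is at most $2\rho^5\Lambda=\rho^{O(P)}=(\log n)^{O(\log\log n/\log K)}$.

Finally, we check that $F(x)\in U$.
By (iii), $F(x)$ has $O(K\log_\rho n)$ nonzero coordinates.
Let $y=F_{j,f}(x)$ be one of them, so $0<y\le\rho^{j+2}$.
The sequence
\[
0=\res{y}{0},\ \res{y}{1},\ \dots,\ \res{y}{j},\ y
\]
is a digit chain.
Indeed, $\res{y}{i}=b\rho^{i-1}\pm\res{y}{i-1}$ for some $b\in[0..\rho]$, and $y=b\rho^j\pm\res{y}{j}$ for some $b\in[0..\rho^2]$.
Since $y\equiv R_jf(x)\pmod{\rho^j}$, Property (P) gives $\res{y}{i}\in S_i(x)$ for $1\le i\le j$.

Concatenate these chains over all nonzero coordinates, keeping only the first occurrence of each number.
The result is a digit chain of length $O(K\log_\rho n)$ that contains every coordinate of $F(x)$.
Taking $L$ to be a sufficiently large constant times $K\log_\rho n$, and padding the chain with zeros, we obtain $F(x)\in U$.
\end{proof}

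\end{document}
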